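\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\cl}[1]{\mathsf{#1}}
\newcommand{\E}{\operatorname*{E}}
\newcommand{\CH}{\mathcal{C}\mathsf{H}}
\newcommand{\bs}{\operatorname{bs}}

\begin{document}

\title{Hierarchies of Quantum and Interactive Proofs\\ Are Infinite Relative to a Random Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rossman, Servedio, and Tan \cite{rst} proved that the polynomial hierarchy is infinite relative to a random oracle. We show that its levels stay apart even against towers of far stronger proof systems. Let $\mathcal{C}$ be any of $\cl{QMA}$, $\cl{QMA}(2)$, $\cl{IP}$, $\cl{QIP}$, $\cl{MIP}$, or $\cl{MIP}^*$. Then for every $k$, with probability $1$ over the oracle, $\cl{\Pi}_k^p$ is not contained in the tower $\mathcal{C}^{\mathcal{C}^{\cdots}}$ of height $k$. The height is optimal. It follows that each of these hierarchies, including the $\cl{QMA}$ hierarchy, is infinite relative to a random oracle.

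Behind this is an average-case depth hierarchy theorem for circuits whose gates are arbitrary partial functions with small fractional $1$-certificates. The proof is short and self-contained. Its main tool is a switching lemma that holds for every product of \emph{local couplings}, the kind of coupling used in Aaronson's counterexample to the Generalized Linial--Nisan Conjecture \cite{aar:gln}.

We also settle a question left open in \cite{aar:gln}: the largest possible average block-sensitivity of an $\cl{AC}^0$ function is $\Theta(n\log\log n/\log n)$.
\end{abstract}

\section{Introduction}\label{INTRO}

How much of the polynomial hierarchy can be short-circuited by a stronger notion of proof? Without oracles, all of it: a single interactive proof captures $\cl{PSPACE}$, and a single proof with entangled provers captures the halting problem \cite{mipstar}. Relative to a random oracle, the question has been studied one proof system at a time. Aaronson \cite{aar:gln} used his counterexample to the Generalized Linial--Nisan Conjecture to separate $\cl{\Pi}_2^p$ from $\cl{P}^{\cl{NP}}$ in this setting, and asked how to go higher. The following are now known to hold with probability $1$.

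\begin{enumerate}
\item[(1)] $\cl{PH}$ is infinite, by Rossman, Servedio, and Tan \cite{rst}. H\aa stad \cite{hastad:avg} extended the underlying circuit bound to larger depths.
\item[(2)] $\cl{coNP}$ is contained in neither $\cl{IP}$ nor $\cl{MIP}$, by Chang et al.\ \cite{chang}.
\item[(3)] $\cl{\Sigma}_{k+1}^p\not\subset\cl{BQP}^{\cl{\Sigma}_k^p}$, and $\cl{PP}$ is not contained in the $\cl{QMA}$ hierarchy $\cl{QMAH}=\cl{QMA}\cup\cl{QMA}^{\cl{QMA}}\cup\cdots$, by Aaronson, Ingram, and Kretschmer \cite{aik}.
\item[(4)] The hierarchy $\cl{QCPH}$, which has a quantum verifier but short classical proofs, is infinite, and its low levels do not contain the high levels of $\cl{PH}$, by Agarwal and Ben-David \cite{abd}.
\end{enumerate}

None of these separates the levels of a hierarchy built from \emph{quantum} proofs or from \emph{interaction}. To our knowledge, it was open whether $\cl{QMAH}$ is infinite relative to a random oracle. We answer this for all the usual proof systems at once:

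\begin{quotation}
\noindent\textit{Relative to a random oracle, no tower of $k$ proof systems contains $\cl{\Pi}_k^p$. This holds whether the proofs are classical or quantum, however long or interactive they are, and with any number of provers, entangled or not.}
\end{quotation}

Since $k$ copies of $\cl{NP}$ give $\cl{\Sigma}_k^p$, the statement is tight: on the hard problems we use, not even $\cl{MIP}^*$ saves a single quantifier. It cannot be obtained by replacing each proof system with a few classical quantifiers in a black-box way, because Raz and Tal \cite{rt} gave an oracle relative to which even $\cl{BQP}$ lies outside $\cl{PH}$.

The obstacle is the number of proofs. A machine with short classical proofs is an OR of exponentially many gates, and one can afford a union bound over them. There are doubly exponentially many essentially different quantum witnesses or prover strategies. We therefore use only one property of a proof system: every accepted input has a \emph{fractional certificate} of small weight. Aaronson, Ingram, and Kretschmer \cite{aik} showed that a random restriction makes a $\cl{QMA}$ query algorithm close to a narrow DNF, and our Lemma \ref{todnf} adapts their idea. A DNF must then be switched to a decision tree. To separate adjacent levels, both steps have to fit inside the removal of \emph{one} layer of the hard function, while leaving the other layers intact.

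We arrange this by revealing each layer of a tree of NOR gates in three rounds. As in \cite{rst}, this is a random \emph{projection}, meaning that all live variables under a gate are tied to one new variable. In place of a switching lemma tailored to one projection, we prove one for any product of local couplings (Lemma \ref{switch}), by a probabilistic form of Razborov's encoding argument \cite{razborov}. Local couplings were defined by Alekseev et al.\ \cite{alekseev}, who showed that they fool DNFs and decision lists. Their prototype is the coupling in \cite{aar:gln} between a random list and a list from which one value has been deleted.

\subsection{Further Implications}

First, our circuit lower bound (Theorem \ref{main}) has strong parameters. On $N$ input bits, it allows $\exp(N^{\Omega(1/k)})$ gates, each making $N^{\Omega(1/k)}$ queries. It bounds the advantage over random guessing by $N^{-\Omega(1/k)}$, and it holds for depths $k$ up to order $\log N/\log\log N$. Up to the constants in the exponents, this is what was known for AND and OR gates \cite{rst,hastad:avg}. So we also get a short proof of the average-case depth hierarchy theorem for $\cl{AC}^0$.

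Second, the level-by-level separations in (1)--(4) are all special cases of a single statement. So are separations for towers that mix different proof systems.

Separately, Aaronson \cite{aar:gln} asked whether every $\cl{AC}^0$ function has average block-sensitivity $O(n/\log n)$. We show that the answer is no, already at depth three, and we find the correct bound.

\subsection{The Future of Quantum Proofs and Random Oracles}

The Aaronson--Ambainis Conjecture was recently proved by Turturean \cite{turturean}. Building on it, Cakan, Khurana, and Tomer \cite{ckt} showed that relative to a random oracle together with a $\cl{PSPACE}$ oracle, $\cl{QCPH}$ and $\cl{PH}$ agree level by level. One might hope to explain our theorem by a similar simulation of $\cl{QMA}$ or $\cl{IP}$ by $\cl{NP}$. We tried to prove such a simulation and did not succeed. It would have to use the randomness of the oracle in an essential way, since there are oracles that put $\cl{QMA}$ outside the whole $\cl{QCMA}$ hierarchy \cite{wang}. Our proof avoids the issue by simulating a proof system only after most of its input has been fixed.

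\subsection{Organization}

Section \ref{BACKGROUND} defines circuits of proof systems and local couplings. Section \ref{LOWER} proves the switching lemma and the circuit lower bound. Section \ref{RORACLE} derives the random oracle separations, Section \ref{BS} treats block-sensitivity, and Section \ref{DISC} lists open problems.

\section{Background}\label{BACKGROUND}

For strings $u,v$ of equal length, $\Delta(u,v)$ is the set of coordinates where they differ. For a vector $\lambda$ of weights, $\lambda(S):=\sum_{i\in S}\lambda(i)$. Logarithms are to base $2$. The \emph{width} of a DNF is the largest number of literals in a term.

The next definition is the one-sided form of fractional certificate complexity, which is equivalent to the randomized certificate complexity of \cite{aar:cert}.

\begin{definition}[verifiable functions]
A partial function $g:\{0,1\}^r\to\{0,1,*\}$ is $K$-verifiable if for every $u$ with $g(u)=1$, there are nonnegative weights $\lambda_u(1),\ldots,\lambda_u(r)$, of total at most $K$, such that
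\[
\lambda_u(\Delta(u,v))\ge 1\qquad\text{for every $v$ with $g(v)=0$.}
\]
We call $\lambda_u$ a fractional certificate for $u$.
\end{definition}

For example, an OR is $1$-verifiable, and a DNF of width $K$ is $K$-verifiable. Negating or fixing some inputs preserves $K$-verifiability. Negating the output need not.

In a \emph{$T$-query proof system} for $g$, a classical or quantum verifier communicates with any number of provers. Only the verifier can query the input, and it does so at most $T$ times. The set of allowed prover strategies is arbitrary, provided that it is the same for all inputs. The \emph{value} on an input is the supremum of the acceptance probability over these strategies. It must be at least $2/3$ on $1$-inputs and at most $1/3$ on $0$-inputs. The following is a standard consequence of the hybrid argument of Bennett et al.\ \cite{bbbv}.

\begin{lemma}\label{hybrid}
If $g$ has a $T$-query proof system, then $g$ is $64T^2$-verifiable.
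\end{lemma}

\begin{proof}
Let $g(u)=1$, and fix a strategy that is accepted on $u$ with probability at least $0.6$. After purification, the verifier and provers together form a $T$-query quantum algorithm. Let $\mu_j(i)$ be the probability that, on input $u$, its $j$th query is to coordinate $i$. Now let $g(v)=0$ and $\Delta:=\Delta(u,v)$. The acceptance probabilities on $u$ and $v$ differ by more than $1/4$, so the final states are at Euclidean distance more than $1/4$. Changing the queries from $u$ to $v$ one at a time, and applying Cauchy--Schwarz, gives
\[
\frac14\le 2\sum_{j=1}^T\sqrt{\mu_j(\Delta)}\le 2\sqrt{T\sum_{j=1}^T\mu_j(\Delta)}.
\]
So we can take $\lambda_u:=64T\sum_j\mu_j$.
\end{proof}

\begin{claim}\label{compose}
If $g$ is $K$-verifiable and $h_1,\ldots,h_r$ are decision trees of depth at most $t$, then $g(h_1,\ldots,h_r)$ is $Kt$-verifiable.
\end{claim}

\begin{proof}
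Given a $1$-input $x$, let $u:=(h_1(x),\ldots,h_r(x))$. For each $j$, add weight $\lambda_u(j)$ to every variable that $h_j$ reads on $x$. Any input that changes the value of $h_j$ differs from $x$ in one of those variables.
\end{proof}

Since our gates are partial functions, we must say what happens when a promise fails.

\begin{definition}[proof circuits]
A $K$-proof circuit is a circuit, with one output gate, in which each gate is labeled by a $K$-verifiable partial function of its incoming wires. Its size is the number of gates, and its depth is the largest number of gates on a path.

An evaluation on input $X$ assigns a bit to every gate, so that whenever a gate's function is defined on the bits entering it, the gate receives that value. The circuit outputs $b$ on $X$ if every evaluation assigns $b$ to the output gate.
\end{definition}

Thus, promises may fail anywhere inside the circuit, as long as the final answer does not depend on how the failures are resolved. An ordinary circuit of depth $k+1$, with an OR on top and bottom fanin $K$, is a $K$-proof circuit of depth $k$.

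\begin{definition}[local couplings \cite{alekseev}]
A random pair $(u^0,u^1)$ of strings of equal length is a $p$-local coupling if, for every coordinate $i$,
\[
\Pr\left[u^0_i\neq u^1_i \mid u^0\right]\le p\qquad\text{and}\qquad \Pr\left[u^0_i\neq u^1_i \mid u^1\right]\le p .
\]
\end{definition}

\section{The Lower Bound}\label{LOWER}

We begin with the switching lemma. Suppose the coordinates of a string are partitioned into blocks, indexed by a set $V$, and each block $v$ carries a pair $(u_v^0,u_v^1)$. For $z\in\{0,1\}^V$, let $x^z$ be the string whose block $v$ equals $u_v^{z_v}$. Each coordinate of $x^z$ is either a constant or a literal of some $z_v$. In the latter case we call the coordinate \emph{unstable}.

\begin{lemma}[switching lemma for local couplings]\label{switch}
Let the pairs $(u_v^0,u_v^1)$ be independent $p$-local couplings, and let $F$ be a DNF of width $w$, where $wp\le 1/16$. Then for every $t\ge1$, the probability that $z\mapsto F(x^z)$ has decision tree depth at least $t$ is at most $2(8wp)^t$.
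\end{lemma}

\begin{proof}
Fix an order on the terms of $F$. Once the pairs are chosen, each term becomes either identically false or a conjunction of literals of $z$. In the second case, it involves $z_v$ exactly when the original term has an unstable coordinate in block $v$. Consider the following decision tree. Take the first term not yet falsified, query all of its unassigned variables, and repeat. Stop when that term is satisfied, or when all terms are falsified.

Suppose this tree has a root-to-leaf path of length $s$. Say the path processes the terms $T_1,\ldots,T_r$, querying the disjoint nonempty sets $V_1,\ldots,V_r\subseteq V$ and receiving the answers $\pi_1,\ldots,\pi_r$. Let $\sigma_j$ be the assignment to $V_j$ that, together with $\pi_1,\ldots,\pi_{j-1}$, satisfies $T_j$. Choose $\zeta\in\{0,1\}^V$ uniformly, independently of the pairs. With probability $2^{-s}$, it agrees with all of $\sigma_1,\ldots,\sigma_r$. In that case:
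\begin{quote}
$(*)$ If we overwrite $\zeta$ by $\pi_1,\ldots,\pi_{j-1}$, obtaining $\zeta^{(j)}$, then $T_j$ is the first term satisfied by $x^{\zeta^{(j)}}$.
\end{quote}
Indeed, $T_j$ is satisfied, and all earlier terms are falsified by $\pi_1,\ldots,\pi_{j-1}$.

Define a \emph{code} to be a list of $s$ triples, each consisting of a position in $\{1,\ldots,w\}$, an answer bit, and a flag bit. A code directs the following process, which starts with the string $x^\zeta$. Find the first term satisfied by the current string. Read triples up to and including the next raised flag. For each one, \emph{name} the coordinate at the given position of the term, and \emph{open} the block containing it, which means learning that block's pair. Then replace each block $v$ just opened by $u_v^a$, where $a$ is the corresponding answer bit, and repeat. The code \emph{succeeds} if this process is well defined, the $s$ opened blocks are distinct, and all $s$ named coordinates are unstable.

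By $(*)$, if there is a path of length $s$ and $\zeta$ agrees with its $\sigma_j$'s, then some code succeeds.

On the other hand, fix a code, and condition on $\zeta$ and $x^\zeta$. The pairs are still independent, and each coordinate is unstable with conditional probability at most $p$. The next coordinate to be named depends only on $x^\zeta$ and on the pairs opened so far, and for success it must lie in an unopened block. So the code succeeds with probability at most $p^s$.

There are $(4w)^s$ codes. Hence a path of length $s$ exists with probability at most $2^s(4wp)^s$. Summing over $s\ge t$ finishes the proof.
\end{proof}

We next define the hard function. For the rest of this section, $t$ is a sufficiently large power of $2$, the integer $k$ satisfies $1\le k\le\sqrt t$, and
\[
p:=t^{-3},\qquad q:=p^5,\qquad m:=\log(1/q).
\]
The function $f_{k,t}$ is a read-once tree of NOR gates, which we call \emph{nodes} to distinguish them from the gates of a proof circuit. A node at level $0$ has $m$ input bits as its children. For $1\le\ell\le k$, a node at level $\ell$ has $W_\ell$ children at level $\ell-1$. The root is at level $k$. On a uniformly random input $X$, a node at level $\ell$ is true with probability $q_\ell$, where
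\[
q_0=q,\qquad q_\ell=(1-q_{\ell-1})^{W_\ell}.
\]
We fix any fanins for which
\[
q/2\le q_\ell\le q\quad\text{for all }\ell<k,\qquad\text{and}\qquad |q_k-1/2|\le q .
\]
These exist because increasing $W_\ell$ by one multiplies $q_\ell$ by $1-q_{\ell-1}\ge1-q$. From $a\le-\ln(1-a)\le a/(1-a)$ we get
\begin{equation}\label{fanin}
(1-q)\ln(1/q_\ell)\le W_\ell\, q_{\ell-1}\le\ln(1/q_\ell).
\end{equation}
Hence $t^{14}\le W_\ell\le t^{16}$. So the input length is $N=t^{\Theta(k)}$, and there are at most $t^{16(k+1)}\le 2^{t/4}$ nodes. Note that $f_{k,t}(X)=1$ is a statement with $k$ alternating quantifiers, beginning with $\forall$, about a predicate on $m$ bits.

Let $z_v$ be the value of node $v$ on $X$. Give each node other than the root three independent coins, each of which is heads with probability $p$. Say that $v$ \emph{survives round $j$} if $z_v=1$ or if its first $j$ coins are all heads. So a node that fails a round is false.

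An \emph{observer} now learns about $X$ from the bottom up. For $\ell=0,1,\ldots,k-1$ in turn, there are three steps.

\begin{enumerate}
\item[($\ell$.1)] The observer learns which level-$\ell$ nodes survive round $1$, and learns the \emph{pattern} $Y_v$ of each level-$\ell$ node that does not.
\item[($\ell$.2)] The observer learns which level-$\ell$ nodes survive round $2$, and learns all remaining patterns at level $\ell$.
\item[($\ell$.3)] The observer learns which level-$\ell$ nodes survive round $3$.
\end{enumerate}

The patterns are defined as follows. Condition on what the observer knows just before step ($\ell$.1). This knowledge consists of separate information about the independent subtrees rooted at the children of level-$\ell$ nodes. So the values of those children are conditionally independent. Let $b_u$ be the conditional probability that child $u$ is true; for an input bit, $b_u=1/2$. Then a level-$\ell$ node $v$ is true with conditional probability
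\[
\beta_v:=\prod_{u\text{ a child of }v}(1-b_u).
\]
Let $\nu_v$ be the conditional distribution of the vector of values of $v$'s children, given in addition that this vector is nonzero. If $z_v=0$, then $Y_v$ is the actual vector of values. If $z_v=1$, then $Y_v$ is a fresh sample from $\nu_v$. (If $\beta_v=1$, put $Y_v:=0$.) We define $b_u$ and $\beta_v$ in the same way for the root and its children, conditioning on everything the observer ever learns.

Two facts follow. First, the children of $v$ have values $(1-z_v)Y_v$. Second, given the knowledge before step ($\ell$.1), the pattern $Y_v$ has distribution $\nu_v$ and is independent of $z_v$ and of the coins of $v$. So patterns say nothing about $z_v$, and just after step ($\ell$.$j$), a node that has survived round $j$ is true with conditional probability
\begin{equation}\label{posterior}
\frac{\beta_v}{\beta_v+(1-\beta_v)p^j}\le\frac{\beta_v}{p^j}.
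\end{equation}
Call a node $v$ other than the root \emph{good} if $\beta_v\le p^4$. By (\ref{posterior}), a good node has $b_v\le p$.

\begin{lemma}\label{good}
Let $v$ be a node other than the root. Then $v$ is good except with probability $2^{-t}$. If $v$ is above level $0$, then it has at most $t$ true children except with probability $2^{-t}$. Finally, the root satisfies $\E|\beta_{\rm root}-1/2|\le\sqrt p+q$.
\end{lemma}

\begin{proof}
We prove the first statement by induction on the level. At level $0$, we have $\beta_v=q\le p^4$. Let $v$ be at level $\ell$, where $1\le\ell<k$. Without any conditioning, the numbers $b_u$ for the children $u$ of $v$ are independent and identically distributed, with mean $q_{\ell-1}$. Let $Z:=\sum_u\min\{b_u,p\}$. By the induction hypothesis and (\ref{fanin}),
\[
\E[Z]\ge W_\ell\,(q_{\ell-1}-2^{-t})\ge 0.9\ln(1/q)=4.5\ln(1/p).
\]
Since $\beta_v\le e^{-Z}$, the node $v$ is good unless $Z<4\ln(1/p)\le\frac89\E[Z]$. The summands of $Z$ lie in $[0,p]$. So by a Chernoff bound, this has probability at most $\exp(-\E[Z]/(162p))\le2^{-t}$.

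The number of true children of $v$ is binomial, with mean at most $m+1$ by (\ref{fanin}). It exceeds $t$ with probability at most $(e(m+1)/t)^t\le2^{-t}$.

For a child $u$ of the root, $\E[b_u^2]\le p\,q_{k-1}+2^{-t}\le2p\,q_{k-1}$. Also $W_kq_{k-1}\le1$ by (\ref{fanin}). Therefore $\E[\beta_{\rm root}]=q_k$, while
\[
\E[\beta_{\rm root}^2]\le\left((1-q_{k-1})^2+2p\,q_{k-1}\right)^{W_k}\le q_k^2\,e^{3p}.
\]
So $\beta_{\rm root}$ has variance at most $p$, and its mean is within $q$ of $1/2$.
\end{proof}

Fix $\ell$ with $1\le\ell<k$. Let $x$ be the vector of values of the level-$(\ell-1)$ nodes, and let $z$ be the vector of values of the level-$\ell$ nodes. We now show that between step ($\ell-1$.2) and step ($\ell$.2), a verifiable function of $x$ turns into a shallow decision tree in $z$. Steps ($\ell-1$.3) and ($\ell$.1) turn it into a DNF, and step ($\ell$.2) switches the DNF.

\begin{lemma}\label{todnf}
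Let $G$ be a $t^2$-verifiable partial function of $x$, chosen by the observer just after step {\rm($\ell-1$.2)}. Then just after step {\rm($\ell$.1)}, the observer can choose a DNF $F$ of width at most $t^2$ such that the following event has probability at most $2\cdot 2^{-t}$: every level-$\ell$ node has at most $t$ true children, $G(x)$ is defined, and $F(x)\neq G(x)$.
\end{lemma}

\begin{proof}
Call a level-$(\ell-1)$ node \emph{free} if it survives round $3$ and its parent survives round $1$. After step ($\ell$.1), the observer knows which nodes are free, and knows the values of all the others. Call a term on the free coordinates \emph{safe} if no $0$-input of $G$ both agrees with these known values and satisfies the term. Let $F$ be the OR of all safe terms of width at most $t^2$. If $G(x)=0$, then $F(x)=0$ by definition.

Now condition on $X$, and on all coins and patterns used through step ($\ell-1$.2). This fixes $G$ and $x$. It does not affect the third coins at level $\ell-1$ or the first coins at level $\ell$. Suppose that $G(x)=1$, with fractional certificate $\lambda$, and that every level-$\ell$ node has at most $t$ true children.

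Partition the coordinates of $x$ into \emph{items}. Each false node is an item by itself, and we attach to it its own third coin. For each level-$\ell$ node that has true children, the set of those children is an item, and we attach to it the first coin of the parent. Call an item \emph{selected} if its coin is heads. Items have size at most $t$, and are selected independently with probability $p$. Every free coordinate lies in a selected item. For a false node this is immediate; for a true node it holds because its parent is false.

Call an item \emph{heavy} if its $\lambda$-weight exceeds $1/t$, and \emph{light} otherwise. There are at most $t^3$ heavy items, so $t$ or more of them are selected with probability at most
\[
\binom{t^3}{t}p^t\le\left(\frac et\right)^t\le2^{-t}.
\]
Let $\Lambda$ be the total weight of the selected light items. Using $e^y-1\le2y$ for $y\in[0,1]$, we have
\[
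\Pr[\Lambda\ge1]\le e^{-t}\E\left[e^{t\Lambda}\right]\le e^{-t}\exp\left(2p\cdot t\cdot t^2\right)=e^{2-t}\le2^{-t}.
\]
Suppose neither of these two events occurs. Consider the term that fixes all free coordinates in heavy items to their values in $x$. It has width at most $t^2$. Any input that satisfies it and agrees with the known values differs from $x$ only on selected light items, which have total weight less than $1$. So the term is safe, and $F(x)=1$.
\end{proof}

\begin{lemma}\label{totree}
Let $F$ be a DNF in $x$ of width at most $t^2$, chosen by the observer just after step {\rm($\ell$.1)}. Suppose that all nodes at levels $\ell-1$ and $\ell$ are good. Then just after step {\rm($\ell$.2)}, except with conditional probability $2^{-t}$, the observer can choose a decision tree $D$ of depth at most $t$ with $D(z)=F(x)$.
\end{lemma}

\begin{proof}
Condition on the observer's knowledge after step ($\ell$.1), which determines whether the nodes in question are good. The blocks are the sets of children of the level-$\ell$ nodes. For each such node $v$, put
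\[
u_v^0:=Y_v,\qquad\qquad u_v^1:=\begin{cases}0&\text{if $v$ survives round $2$,}\\ Y_v&\text{otherwise.}\end{cases}
\]
The observer knows these pairs after step ($\ell$.2). Every true node survives, so $x=x^z$.

The pairs are conditionally independent, and we claim that they are $2p$-local. This is trivial if $v$ failed round $1$. Otherwise, $Y_v$ has distribution $\nu_v$ and is independent of whether $v$ survives round $2$. By (\ref{posterior}), $v$ survives with probability at most $p+\beta_v/p\le2p$. So given $u_v^0$, each coordinate is unstable with probability at most $2p$.

Next condition on $u_v^1$, and recall that $Y_v\neq0$. If $u_v^1\neq0$, then $v$ did not survive, and no coordinate is unstable. If $u_v^1=0$, then $v$ survived, and $Y_v$ still has distribution $\nu_v$. The coordinate of a child $i$ is then unstable with probability
\[
\Pr_{Y\sim\nu_v}[Y_i=1]=\frac{b_i}{1-\beta_v}\le 2p .
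\]
This proves the claim. By Lemma \ref{switch}, the failure probability is at most $2(8\cdot t^2\cdot2p)^t=2(16/t)^t\le2^{-t}$.
\end{proof}

Lemmas \ref{good}, \ref{todnf}, and \ref{totree} together let us remove one layer of a proof circuit for each level of the tree.

\begin{theorem}\label{main}
Let $t$ be a sufficiently large power of $2$, and let $1\le k\le\sqrt t$. Then every $t$-proof circuit $C$ of depth at most $k$ and size at most $2^{t/2}$ satisfies
\[
\Pr_X\left[C\text{ outputs }f_{k,t}(X)\right]\le\frac12+\frac2t .
\]
\end{theorem}

\begin{proof}
Discard all gates that do not feed into the output gate. Call the remaining gates, other than the output gate, \emph{internal}. They have depth at most $k-1$.

Just after step ($\ell$.2), the observer will assign a decision tree of depth at most $t$, in the values of the level-$\ell$ nodes, to every input bit and to every internal gate of depth at most $\ell$. Call this assignment \emph{valid} if, on the actual values of the nodes, the trees of the input bits give $X$, and the tree of each gate gives a bit allowed by the definition of an evaluation.

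For $\ell=0$, the input bits under a node $v$ equal $(1-z_v)Y_v$, so trees of depth $1$ suffice.

Now let $1\le\ell<k$, and define $x$ and $z$ as before. Let $g$ be an internal gate of depth $\ell$. Compose its function with the trees already assigned to its incoming wires. By Claim \ref{compose}, the result is a $t^2$-verifiable function $G$ of $x$. Apply Lemma \ref{todnf} and then Lemma \ref{totree}, and assign the resulting tree to $g$ (or a constant, if there is none). Unless one of these lemmas fails, the tree equals $G(x)$ whenever $G(x)$ is defined. In all the older trees, substitute $x=x^z$. This changes no values and increases no depths.

Take a union bound over the at most $2^{t/2}$ gates and $2^{t/4}$ nodes. Except with probability
\[
\eta:=\left(3\cdot2^{t/2}+2\cdot2^{t/4}\right)2^{-t},
\]
all nodes below the root are good, and the assignment after step ($k-1$.2) is valid.

From now on, let $z$ be the vector of values of the root's children. Let $G$ be the output gate composed with the trees of its incoming wires, which is a $t^2$-verifiable function of $z$. A valid assignment extends to an evaluation of $C$. In this evaluation the output gate receives $G(z)$ if that is defined, and can receive either bit otherwise. So when the assignment is valid, $C$ can output $f_{k,t}(X)$ only if
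\begin{equation}\label{win}
\big(z=0\text{ and }G(z)=1\big)\quad\text{or}\quad\big(z\neq0\text{ and }G(z)=0\big).
\end{equation}

Condition on the observer's final knowledge. It determines $G$, as well as whether all children of the root are good; suppose they are. Then $z=0$ with probability $\beta_{\rm root}$, and each coordinate of $z$ is $1$ with probability at most $p$. If $G(0)\neq1$, then (\ref{win}) has probability at most $1-\beta_{\rm root}$. If $G(0)=1$, with fractional certificate $\lambda$, then
\[
\Pr[G(z)=0]\le\E\left[\lambda(\Delta(0,z))\right]\le t^2p=\frac1t ,
\]
so (\ref{win}) has probability at most $\beta_{\rm root}+1/t$. By Lemma \ref{good}, the overall success probability is at most
\[
\frac12+\E\left|\beta_{\rm root}-\frac12\right|+\frac1t+\eta\le\frac12+\frac2t .
\]
\end{proof}

The depth cannot be increased, since $f_{k,t}$ is computed exactly by an ordinary circuit of depth $k+1$, size $O(N)$, and bottom fanin $m$, with an AND on top. Indeed, the \emph{complement} of $f_{k,t}$ has an $m$-proof circuit of depth $k$.

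\section{Random Oracle Separations}\label{RORACLE}

Let $\mathcal C$ be a class defined by proof systems with polynomial-time verifiers. Examples are $\cl{NP}$, $\cl{MA}$, $\cl{AM}$, $\cl{IP}$, $\cl{MIP}$, $\cl{QCMA}$, $\cl{QMA}$, $\cl{QMA}(2)$, $\cl{QIP}$, and $\cl{MIP}^*$.

We define the tower $\CH_k^A$ using promise problems, as is usual for $\cl{QMAH}$ \cite{aik}. A problem at level $1$ is a promise problem in $\mathcal C^A$. A problem at level $j>1$ has a verifier with access to $A$ and to a promise problem at level $j-1$. That verifier must satisfy its completeness and soundness conditions however the queries outside the promise are answered. Then $\CH_k^A$ is the class of languages at level $k$. Allowing only languages at the lower levels would give a smaller class, so our lower bound covers that definition too.

\begin{theorem}\label{oracle}
With probability $1$ over a random oracle $A$, for every $k\ge1$ we have
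\[
(\cl{\Pi}_k^p)^A\not\subset\CH_k^A .
\]
This remains true if different levels of the tower use different proof systems. In particular, for each class $\mathcal C$ listed above, $\CH_k^A\neq\CH_{k+1}^A$ for every $k$.
\end{theorem}

\begin{proof}
Fix $k$. For each sufficiently large $n$, reserve a region of $A$ to hold an input $X_n$ of $f_{k,2^n}$. The regions are disjoint, and the $n$th one consists of strings whose lengths lie between $n$ and $O(kn)$. Let
\[
L^A:=\{1^n: f_{k,2^n}(X_n)=1\}.
\]
Suitable fanins $W_1,\ldots,W_k$ can be found in time polynomial in $n$, by binary search and repeated squaring with polynomially many bits of precision. So $L^A\in(\cl{\Pi}_k^p)^A$.

Fix verifiers $V_1,\ldots,V_k$ for the $k$ levels. On input $1^n$, only strings of polynomial length can be reached by chains of queries. Build a circuit $C_n$ with one gate for each level $j$ and each string $y$ within the relevant length bound for that level. The inputs to this gate are bits of $A$ and gates at level $j-1$. Its function is $1$ if $V_j$ has value at least $2/3$ on $y$, is $0$ if the value is at most $1/3$, and is undefined otherwise. The output gate is the one for level $k$ and the string $1^n$.

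By Lemma \ref{hybrid}, $C_n$ is an $n^{O(1)}$-proof circuit, of depth at most $k$ and size $2^{n^{O(1)}}$. Suppose the verifiers witness $L^A\in\CH_k^A$. Then by induction on $j$, every evaluation of $C_n$ agrees with the level-$j$ problem on its promise. Hence $C_n$ outputs $f_{k,2^n}(X_n)$ for all large $n$.

However, for large $n$, Theorem \ref{main} applies with $t=2^n$. So however we fix the bits of $A$ outside $X_n$, the circuit $C_n$ is correct with probability at most $0.6$ over $X_n$. Following Bennett and Gill \cite{bg}, choose large $n_1<n_2<\cdots$ so far apart that $C_{n_i}$ reads no bit of $X_{n_j}$ for $j>i$. The correctness of $C_{n_1},\ldots,C_{n_{j-1}}$ is determined by the bits outside $X_{n_j}$. So the first $j$ of these circuits are all correct with probability at most $0.6^j$, and all of them are correct with probability $0$. There are only countably many choices of $k$ and of verifiers, which proves the separation.

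Finally, each listed class contains $\cl{NP}$ relative to every oracle. Therefore $(\cl{\Pi}_k^p)^A\subseteq(\cl{\Sigma}_{k+1}^p)^A\subseteq\CH_{k+1}^A$.
\end{proof}

Taking $\mathcal C=\cl{NP}$ recovers the theorem of \cite{rst}, and taking $k=1$ recovers that of \cite{chang}. A $\cl{BQP}^{\cl{\Sigma}_k^p}$ machine gives a proof circuit of depth $k+1$, which recovers the first separation of \cite{aik} listed in Section \ref{INTRO}. The $k$th level of $\cl{QCPH}$ gives a proof circuit of depth $k$, once the innermost quantifier is merged with the quantum verifier, which recovers the separation of \cite{abd}.

\section{The Average Block-Sensitivity of $\cl{AC}^0$}\label{BS}

A set of coordinates is a \emph{sensitive block} of $f$ at $x$ if flipping all of them changes $f(x)$. Let $\bs_x(f)$ be the largest number of disjoint sensitive blocks at $x$, and let $\overline{\bs}(f)$ be its average over $x\in\{0,1\}^n$. Both the Tribes function and the surjectivity function of \cite{aar:gln} have $\overline{\bs}(f)=\Omega(n/\log n)$. One can do better, because a single well-chosen bit flip can set $\log\log n$ bits of a syndrome.

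\begin{theorem}\label{bsthm}
Every $f\in\cl{AC}^0$ satisfies $\overline{\bs}(f)=O(n\log\log n/\log n)$. Moreover, some function with depth-three circuits of size $O(n^2)$ satisfies $\overline{\bs}(f)=\Omega(n\log\log n/\log n)$.
\end{theorem}

\begin{proof}
We start with the construction. Let $r:=\lfloor\log\log n\rfloor$ and $M:=2^r$. Let $s$ be the least integer with $sM^s\ge n$, so that $s=\Theta(\log n/\log\log n)$. A \emph{cell} consists of $M$ bits indexed by $\mathbb F_2^r$. Its \emph{syndrome} is the sum of the indices of its $1$ bits, which is uniform for a random input. Form $L:=\lfloor n/(sM)\rfloor\le M^{s-1}$ disjoint groups of $s$ cells each. Let $f(x)=1$ if there is a group whose $s$ syndromes are all equal.

The statement that a cell has syndrome $c$ is a CNF with at most $2^M\le n$ clauses. Taking an OR over groups and over values of $c$ gives a depth-three circuit of size $O(n^2)$. Also,
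\[
\Pr[f(x)=0]=\left(1-M^{1-s}\right)^L\ge\frac14 .
\]
Fix a $0$-input, a group, and a value $c\in\mathbb F_2^r$. In each cell of the group, if the syndrome is $\sigma$, flip the bit indexed by $\sigma+c$. All the syndromes become $c$, so this block is sensitive. Different groups or different values of $c$ give disjoint blocks. Hence $\overline{\bs}(f)\ge LM/4=\Omega(n/s)$.

For the upper bound, we use the following standard consequence of H\aa stad's switching lemma \cite{hastad,lmn}. For $f\in\cl{AC}^0$, there is a $\rho_0=1/\operatorname{polylog}n$ such that, if we leave each variable free with probability $\rho_0$ and fix the rest according to a uniform $x$, then the restricted function has a decision tree of depth $O(\log n)$, except with probability $1/n$.

Now keep each free variable free with probability $1/\log^2n$, again fixing the others according to $x$. Except with probability $O(1/\log n)$, no variable on the path of $x$ in the tree stays free, and the function becomes constant. So with $\rho:=\rho_0/\log^2n$, freeing each variable with probability $\rho$ leaves $f$ nonconstant with probability $O(1/\log n)$.

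Let $h:=\lfloor\log n/(2\log(1/\rho))\rfloor=\Omega(\log n/\log\log n)$, so that $\rho^h\ge n^{-1/2}$. If $\bs_x(f)\ge2n/h$, then $x$ has at least $n/h$ disjoint sensitive blocks of size at most $h$. One of them is entirely free with probability at least $1-e^{-\sqrt n/h}\ge1/2$, and then the restricted function is nonconstant. Therefore $\Pr_x[\bs_x(f)\ge2n/h]=O(1/\log n)$, and $\overline{\bs}(f)\le2n/h+O(n/\log n)$.
\end{proof}

\section{Discussion}\label{DISC}

The proof of Theorem \ref{main} never looks at a witness, a message, or a prover. It uses only the fact that a verifier which has been convinced is unlikely to notice a few randomly placed changes to its oracle. This fact is one-sided, just as it is for $\cl{NP}$, and that is why each proof system is worth exactly one quantifier.

Two problems remain open.

\begin{enumerate}
\item[(1)] Let $g$ be $K$-verifiable. Is there a DNF of width $\operatorname{poly}(K,1/\varepsilon,\log N)$ that disagrees with $g$ on at most an $\varepsilon$ fraction of $\{0,1\}^N$, counting only inputs where $g$ is defined? This would be a one-sided analogue of the Aaronson--Ambainis theorem, and would say that quantum and interactive proofs gain nothing over $\cl{NP}$ in query complexity on random inputs.
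\item[(2)] Is the hierarchy $\cl{QPH}$ of Gharibian et al.\ \cite{gsssy}, in which the quantifiers themselves range over quantum states, infinite relative to some oracle? Our method does not apply to it. An outer quantum quantifier acts like an OR of doubly exponentially many subcircuits, and a union bound cannot handle that many.
\end{enumerate}

\end{document}
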